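\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title[Compact non-K\"ahler Ricci solitons]{Compact non-K\"ahler Ricci solitons: a connect sum construction via uniform weighted estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C25, 53E20, 58J05}

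\begin{document}

\begin{abstract}
We prove that every closed simply connected $5$-manifold whose second homology is torsion-free of rank at least two carries infinitely many shrinking Ricci solitons which are not Einstein. These solitons are irreducible and, for dimensional reasons, not K\"ahler. Thus a compact Ricci soliton need not be a product of Einstein and K\"ahler ones.

The metrics are obtained by a ``parametric connect sum'' between a collapsing quotient of $S^3\times S^2$ and the Riemannian Schwarzschild metric. The main tools are weighted estimates which are uniform in the gluing parameter, and an expansion of Perelman's functional on the obstruction space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A standard way to solve a geometric PDE is to begin with a singular or collapsed solution and to repair it by gluing in a local model. Pacini \cite{pacini} developed the linear analysis for such constructions at isolated conical points, in a form independent of the equation. The purpose of estimates of this kind is to produce solutions which other methods do not reach. Here we pursue this for the equation of \textit{shrinking Ricci solitons},
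\begin{equation}\label{eq:soliton}
\Ric(g)+\nabla^2f=g.
\end{equation}

Up to scale, every Ricci soliton on a closed manifold is either Einstein or a solution of Equation \ref{eq:soliton} with $f$ non-constant \cite{perelman}. The second alternative does not occur in dimensions two and three \cite{hamilton}, \cite{ivey}. It does occur in K\"ahler geometry, by work of Koiso \cite{koiso}, Cao \cite{cao}, Wang-Zhu \cite{wangzhu} and others. It is a long-standing question whether there are any compact examples besides K\"ahler solitons and their products with Einstein manifolds, up to coverings; cf. the survey \cite{caosurvey} and the numerical search in \cite{dhw}. The goal of this paper is to construct such examples. To our knowledge they are the first, in any dimension. The construction has two steps.

\

\textbf{Step 1:} The Einstein manifold $L=S^3\times S^2$ has an infinitesimal deformation as a soliton, in which the radius of $S^3$ varies over $S^2$. This deformation is obstructed. If $b$ is its amplitude, Perelman's functional behaves like $-b^4$ and has no critical point with $b\neq0$. We choose a free circle action on $L$ and divide by its subgroup $\Z_p$, so that the orbits have length of order $\ep=1/p$. We then replace a neighbourhood of $j$ orbits with copies of the Ricci-flat Schwarzschild metric on $\R^2\times S^3$, scaled by $\ep$. On the $4$-dimensional orbit spaces this is a connect sum in the sense of \cite{pacini}: an asymptotically conical end is attached at each of $j$ conical points modelled on $\R^4$.

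\

\textbf{Step 2:} We solve Equation \ref{eq:soliton} modulo two obstructions, which correspond to $b$ and to the position of the local models. The local models add a term of order $\ep^2$ to the functional. For a suitable circle action the result, after eliminating the position, behaves like
$$-b^4+c\,\ep^2b^2,\qquad c>0.$$
This function has a critical point with $b$ comparable to $\ep$, which gives a soliton with non-constant $f$.

\

The main results are Theorem \ref{thm:main} and Corollary \ref{cor:main}. They show that \textit{every closed simply connected $5$-manifold with torsion-free second homology of rank at least two carries infinitely many irreducible, non-Einstein, shrinking Ricci solitons}. This includes $\#k(S^2\times S^3)$ for all $k\geq2$.

Several ingredients come from earlier work. From \cite{pacini} we take the use of parameter-dependent necks and of weighted spaces on closed manifolds, and the strategy of inverting uniformly, transversally to the kernel. Infinitesimal deformations of solitons and their obstructions were studied by Podest\`a-Spiro \cite{podestaspiro}, Kr\"oncke \cite{kroncke} and, for products with $S^2$, Sun-Zhu \cite{sunzhu}. Surgery on short circles goes back, for positive Ricci curvature, to Sha-Yang \cite{shayang}. Gluing a black hole metric with a discrete parameter is the idea of Anderson's Dehn filling \cite{anderson}, and a small local model exerts an obstruction also in Biquard's work \cite{biquard}. Positive Einstein metrics on connected sums of $S^2\times S^2$ have recently been found by Ozuch \cite{ozuch}, Li-Sun \cite{lisun}, Broder-Lafuente \cite{broderlafuente} and Chu-Stern \cite{chustern}; we do not use these results. What is new here is the balance between the obstruction on $S^3\times S^2$ and the mass of the local models.

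The paper has three parts. Part 1 studies the two building blocks. Part 2 defines the connect sums and proves the uniform estimates. Part 3 solves the nonlinear problem.

One comment on dimensions is in order. Products with spheres give examples outside the previously known class in every dimension $n\geq7$. Our method says nothing about dimensions four and six.

\section{Preliminaries}

A \textit{pair} $z=(g,f)$ consists of a metric and a function. We write its variations as $v=(h,k)$, and $\Lie_Yz=(\Lie_Yg,Yf)$. We use $\Delta=\tr\nabla^2$ and denote scalar curvature by $R$. Consider the following version of Perelman's functional:
$$\W(z):=\int\left(R+|\nabla f|^2+2f-3\right)e^{-f}\vol_g.$$
Its first variation is
\begin{multline*}
D\W(v)=\int\Big[-\langle\Ric+\nabla^2f-g,h\rangle\\+\left(\tfrac12\tr h-k\right)\left(R+2\Delta f-|\nabla f|^2+2f-5\right)\Big]e^{-f}\vol_g.
\end{multline*}
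Critical points thus solve Equation \ref{eq:soliton}. In dimension five, $(g,0)$ is critical if $\Ric(g)=g$. Dropping the terms $2f-3$ gives the \textit{steady} functional, which is what survives under blow-up. Ricci-flat metrics with constant $f$ are critical for it.

Fix a reference pair $(g_0,0)$. Let $E(z)$ be the gradient of $\W$ with respect to the $L^2$ product $(\cdot,\cdot)$ defined by $g_0$. Set
$$Bv:=\dv_{g_0}h,\qquad P:=DE_{(g_0,0)}+B^*B,\qquad QY:=B\Lie_Y(g_0,0).$$
Then $B^*Y=-\frac12\Lie_Y(g_0,0)$ and $Q=-2BB^*$. We use the same notation in the steady case.

\begin{lemma}\label{l:gauge}
The operators $P$, $Q$ are elliptic and formally self-adjoint. If $(g_0,0)$ is critical and $Pv=0$, then $QBv=0$.
\end{lemma}
\begin{proof}
Self-adjointness and the ellipticity of $Q$ are clear. At a critical point, diffeomorphism invariance gives $DE\circ B^*=0$, hence $B\circ DE=0$. This proves the last claim.

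The same identities hold for the principal symbols at any reference metric. So if the symbol of $P$ at a covector $\omega\neq0$ kills $v$, then so do the symbols of $B$ and $DE$. Comparing the trace of the tensor equation with the scalar equation gives $k=0$. Then $h$ lies in the kernel of the symbol of the linearized Ricci tensor, so $h=\omega\otimes Y+Y\otimes\omega$. The symbol of $B$ now forces $Y=0$.
\end{proof}

We will work with circle-invariant tensors on regions with coordinates $(\tau,y)\in S^1\times\R^4$. Set $r:=|y|$ and $g_\flat:=d\tau^2+|dy|^2$. On such tensors the operators $P$, $Q$ of $g_\flat$ are homogeneous constant-coefficient elliptic systems on $\R^4$. An estimate $O(r^\beta)$ will always include the estimates $O(r^{\beta-i})$ for the derivatives of order $i$.

\begin{remark}\label{rem:asymptotics}
We will use the following standard facts. They follow from the fundamental solution, which is homogeneous of degree $-2$, and from \cite{lockhartmcowen}. Let $A_0$ be a homogeneous constant-coefficient elliptic system of order two on $\R^4$.
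\begin{enumerate}
\item A solution on $\R^4\setminus\{0\}$ which is bounded by $Cr^\beta$, with $\beta=\pm\frac12$, vanishes. Indeed it extends across the origin, and is then a polynomial.
\item Let $A$ be an elliptic operator on a manifold with one such end, where it equals $A_0+O(r^{-2})\nabla^2+O(r^{-3})\nabla+O(r^{-4})$. A solution which is $O(r^{3/2})$ equals an affine function of $y$ plus $O(r^{-1/2})$. The remainder is $O(r^{-3/2})$ if the affine function is constant, and $O(r^{-2})$ if it is zero.
\item If $A$ is also formally self-adjoint, it is Fredholm of index zero from the H\"older space of sections which are $O(r^{-3/2})$ to that of sections which are $O(r^{-7/2})$.
\end{enumerate}
\end{remark}

\part{The building blocks}

In this part we describe the obstructed deformation of $S^3\times S^2$, and we show that the local model has no deformations other than translations.

\section{The product $S^3\times S^2$}

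\begin{definition}\label{def:L}
Let $L\subset\mathbb{C}^3\times\R$ be defined by $|q_1|^2+|q_2|^2=2$, $|q_3|^2+x^2=1$. Its metric $g_0=g_{S^3}+g_{S^2}$ satisfies $\Ric(g_0)=g_0$. Set $z_0:=(g_0,0)$ and $V:=\vol(L)$. Consider the free circle action
$$e^{i\tau}\cdot(q_1,q_2,q_3,x):=(e^{i\tau}q_1,e^{i\tau}q_2,e^{3i\tau}q_3,x).$$
Its generator $\xi$ satisfies $|\xi|^2=2+9(1-x^2)$.

Let $\Gamma_0$ be the group generated by this circle, the rotations of $q_2$, and simultaneous conjugation of the $q_i$. Fix $j\geq1$. Let $\Gamma$ be generated by $\Gamma_0$ and $q_3\mapsto e^{2\pi i/j}q_3$. Let $\iota$ be the reflection $x\mapsto-x$.
\end{definition}

From now on all tensors on $L$ are $\Gamma$-invariant, and all diffeomorphisms commute with $\Gamma$. They need not be invariant under $\iota$.

Let $O$ be the circle through $o=(\sqrt2,0,1,0)$. Its stabilizer is $\Gamma_0$ and it has $j$ images under $\Gamma$. Near $O$ we use the coordinates $(\tau,y)\mapsto e^{i\tau}\cdot\exp_o(y/\sqrt{11})$, with $y$ in the normal space to $O$. Then $\xi=\partial_\tau$, and $g_0=11g_\flat$ along $O$. We let $(y_1,y_2)$ point along $q_2$ and $y_4$ along $x$. The group $\Gamma_0$ acts by translations of $\tau$, rotations of $(y_1,y_2)$, and the map
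$$(\tau,y_1,y_2,y_3,y_4)\mapsto(-\tau,y_1,-y_2,-y_3,y_4).$$
The $\Gamma_0$-invariant circles near $O$ are therefore the $O_a:=\{y=(0,0,0,a)\}$. The only invariant constant vector fields are the multiples of $\partial_{y_4}$, and no non-zero infinitesimal rotation of $\R^4$ is invariant.

\begin{lemma}\label{l:outerkernel}
On $L$ the operator $Q$ is invertible. The kernel of $P$ is spanned by a single element $\kappa_0$, which differs by a Lie derivative from $(2x\,g_{S^3},3x)$.
\end{lemma}
\begin{proof}
A Killing field commuting with $\xi$ and with the rotations of $q_2$ is a combination of the rotations of $q_1,q_2,q_3$. Conjugation reverses these. So there are no invariant Killing fields, and $Q$ is invertible. By Lemma \ref{l:gauge}, $\ker P=\ker DE\cap\ker B$.

Let $(h,k)$ lie in this space and set $\Delta_E:=\nabla^*\nabla-2\mathring{R}$. The linearized soliton equation says that $\Delta_Eh$ is a Lie derivative of $g_0$. On an Einstein manifold $\Delta_E$ preserves divergence-free tensors, so $\Delta_Eh=0$.

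The operator $\Delta_E$ preserves the splitting of $h$ into mixed tensors, trace-free tensors along each factor, and multiples of $g_{S^3}$ and of $g_{S^2}$. On the first two types it is positive. On the last two it acts as $-\Delta-2$. The spectra of $-\Delta$ on the factors begin with $0,\frac32,4$ and $0,2,6$. By invariance, $h$ is thus a combination of $x\,g_{S^3}$ and $x\,g_{S^2}=-\nabla^2x$. The latter is a Lie derivative.

Finally $h$ determines $k$. Indeed, if $h=0$ the tensor equation makes $k$ constant and the scalar equation makes it zero. The next lemma shows that $(2x\,g_{S^3},3x)$ does lie in $\ker DE$.
\end{proof}

\begin{lemma}\label{l:warped}
Set $\sigma:=1-x^2$, $u:=tx+\frac12t^2\sigma$, $\alpha:=-\frac34t^2\sigma$ and
$$\tilde z_t:=\left(e^{2u}g_{S^3}+e^{2\alpha}g_{S^2},\ 2\alpha+3u\right).$$
Then $E(\tilde z_t)=O(t^3)$ and $\W(\tilde z_t)=V(2-\frac65t^4)+O(t^6)$. Furthermore, for this pair,
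\begin{equation}\label{eq:mass}
\log\left(e^{-f}|\xi|^3\right)=\tfrac32\log11-\tfrac{15}{44}t^2-\tfrac{27}{22}(x+t)^2+O(|t|^3+|x|^3).
\end{equation}
\end{lemma}
\begin{proof}
Consider $g=e^{2u}g_{S^3}+\gamma$ and $f=F+3u$, where $\gamma$ is a metric on $S^2$ with curvature $K$. The equation $E=0$ reads
\begin{gather*}
(K-1)\gamma+\nabla^2F-3\,du^2=0,\qquad \Delta u-\langle\nabla F,\nabla u\rangle+1-e^{-2u}=0,\\
2K+2\Delta F-|\nabla F|^2-3|\nabla u|^2+3e^{-2u}+6u+2F-5=0,
\end{gather*}
with all operators those of $\gamma$. On the unit sphere $\nabla^2x=-x\,g_{S^2}$ and $|\nabla x|^2=\sigma$. In our case $F=2\alpha$. Modulo $t^3$ we find $K=1+3t^2x^2$ and $\nabla^2F=3t^2(dx^2-x^2g_{S^2})$. Substitution shows that all three equations hold modulo $t^3$.

Since $F=2\alpha$, the measure $e^{-f}\vol_g$ is that of $g_0$. After integration by parts, $\W(\tilde z_t)/V$ is the average over the unit sphere of
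$$2e^{-2\alpha}+4\alpha-3e^{-2\alpha}|\nabla u|^2+3e^{-2u}+6u-3.$$
Odd powers of $t$ average to zero. The coefficient of $t^2$ is $6x^2-3\sigma$. The coefficient of $t^4$ is $-\frac34\sigma^2-9x^2\sigma+2x^4$. The averages of $x^2,\sigma^2,x^2\sigma,x^4$ are $\frac13,\frac8{15},\frac2{15},\frac15$, so these coefficients average to $0$ and $-\frac65$.

Finally, $e^{-f}|\xi|^3=e^{-2\alpha}(2+9e^{2\alpha-2u}\sigma)^{3/2}$. To second order in $(t,x)$ we have $-2\alpha=\frac32t^2$ and $e^{2\alpha-2u}\sigma=1-\frac32t^2-(x+t)^2$. This gives Equation \ref{eq:mass}.
\end{proof}

\begin{remark}
If the weight $3$ in Definition \ref{def:L} is replaced by $l$, the coefficient $-\frac{15}{44}$ becomes $\frac32\big(1-\frac{3l^2}{2(2+l^2)}\big)$. We will need it to be negative, which happens exactly for $|l|>2$. In particular the Hopf action would not do.
\end{remark}

We measure the amplitude of the deformation in a way which is invariant under diffeomorphisms and does not see the region near $O$. Let $\psi$ be a smooth non-increasing function, positive on $(-\infty,3)$ and zero on $[3,\infty)$. For $z$ near $z_0$ set
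$$\K(z):=c_0\left(\int_{x>1/2}-\int_{x<-1/2}\right)\psi\left(|\xi|_g^2\right)e^{-f}\vol_g.$$
The integrand is supported in $\{|x|>3/4\}$, so $\K$ is invariant under diffeomorphisms near the identity. It is odd under $\iota$. Its derivative at $z_0$ along $\kappa_0$ is $c_0\int4|x|\psi'\neq0$. We choose $c_0$ so that $D\K(\kappa_0)=1$.

\begin{prop}\label{prop:outer}
For small $b$ there are smooth pairs $z_b=(g_b,f_b)$ and numbers $\mu(b)$, depending smoothly on $b$, such that
$$E(z_b)=\mu(b)\nabla\K(z_b),\qquad\K(z_b)=b,\qquad\iota^*z_b=z_{-b},\qquad\mu(0)=0.$$
They have the following properties.
\begin{enumerate}
\item $f_b=3bx+O(b^2)$.
\item $w(b):=\W(z_b)=V(2-\frac65b^4)+O(b^6)$.
\item Let $m(b,a)$ be the value of $e^{-f_b}|\xi|_{g_b}^3$ on $O_a$. At $(0,0)$ the function $m$ has a critical point with negative definite Hessian.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the system
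\begin{equation}\label{eq:outer}
E(z)-\mu\nabla\K(z)+B^*B(z-z_0)=0,\qquad\K(z)=b.
\end{equation}
Its linearization at $(z_0,0)$ is $(v,\mu)\mapsto(Pv-\mu\nabla\K,D\K(v))$. This is invertible by Lemma \ref{l:outerkernel}. The Implicit Function Theorem and elliptic regularity give a smooth family of solutions. Uniqueness gives the symmetry under $\iota$.

Pairing the first equation with $\Lie_Yz_b$ gives $(B(z_b-z_0),B\Lie_Yz_b)=0$ for all $Y$. The map $Y\mapsto B\Lie_Yz_b$ is close to $Q$, hence surjective. So $B(z_b-z_0)=0$.

Since $Q$ is invertible, there are diffeomorphisms $\Phi_t=\exp(tY_1+t^2Y_2)$ with $B(\Phi_t^*\tilde z_t-z_0)=O(t^3)$. By parity $\K(\tilde z_t)=t+O(t^3)$. Thus $(\Phi_b^*\tilde z_b,0)$ solves Equation \ref{eq:outer} up to $O(b^3)$, and so $z_b=\Phi_b^*\tilde z_b+O(b^3)$. This proves (1). Together with $E(\tilde z_b)=O(b^3)$ it proves (2). The maps $\Phi_b$ permute the circles $O_a$, so (3) is Equation \ref{eq:mass} after a change of coordinates.
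\end{proof}

\section{The local model}

The Riemannian Schwarzschild-Tangherlini metric \cite{tangherlini} is
$$\hat g:=N^2d\tau^2+\left(1+\frac1{4r^2}\right)^2|dy|^2,\qquad N:=\frac{4r^2-1}{4r^2+1},\qquad r\geq\frac12.$$
With $\tau\in\R/2\pi\Z$ it is a smooth complete Ricci-flat metric on $\hat L:=\R^2\times S^3$. Its isometry group is $O(2)\times O(4)$, which contains $\Gamma_0$. At infinity
\begin{equation}\label{eq:tail}
\hat g=g_\flat+r^{-2}\left(-d\tau^2+\tfrac12|dy|^2\right)+O(r^{-4}).
\end{equation}
Let $\hat P$, $\hat Q$ be the operators of the steady functional at $(\hat g,0)$.

The next lemma is a form of the perturbative uniqueness of black holes, cf. Kodama \cite{kodama}. We give a direct proof, by linearizing the cylindrical ansatz of Agostiniani-Mazzieri \cite{am}.

\begin{lemma}\label{l:rigidity}
Let $h=O(r^{-2})$ be a smooth circle-invariant tensor on $\hat L$ with $D\Ric_{\hat g}(h)=0$. Then $h=\Lie_Y\hat g$ for a circle-invariant vector field $Y=O(r^{3/2})$.
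\end{lemma}
\begin{proof}
We treat separately the parts of $h$ which are odd and even under $\tau\mapsto-\tau$.

The odd part is $2N^2d\tau\cdot A$, where $A=O(r^{-2})$ is a smooth $1$-form on $\{r\geq\frac12\}\subset\R^4$. The equation is $d(N^3*dA)=0$. Integration by parts gives $dA=0$. Thus $A=d\phi$ with $\phi$ bounded, and we take $Y=\phi\,\partial_\tau$.

The even part is a variation of a static metric $N^2d\tau^2+\gamma$. Smoothness on $\hat L$ means that the conditions $N=0$, $|\nabla N|_\gamma=1$ at $r=\frac12$ are preserved to first order. Set $s:=\operatorname{artanh}N$ and $\gamma':=(1-N^2)\gamma$. With respect to $\gamma'$ the static vacuum equations become
\begin{equation}\label{eq:static}
\Delta s=0,\qquad\Ric=2\coth(2s)\nabla^2s-2\,ds^2+2|\nabla s|^2\gamma'.
\end{equation}
For $\hat g$ itself, $s=\log2r$ and $\gamma'$ is the cylinder $[0,\infty)\times S^3$ over the unit sphere. Since $h=O(r^{-2})$, the variations $\dot s$ and $\eta:=\dot\gamma'$ are bounded on the cylinder, with all derivatives. Also $\dot s$ vanishes at $s=0$. After subtracting the Lie derivative along $\dot s\,\partial_s$ we may assume $\dot s=0$.

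The Bochner formula and Equation \ref{eq:static} give
$$\Delta|\nabla s|^2=2|\nabla^2s|^2+2\coth(2s)\langle\nabla|\nabla s|^2,\nabla s\rangle.$$
On the cylinder $\nabla^2s=0$ and $|\nabla s|=1$. Hence the variation $-\eta_{ss}$ of $|\nabla s|^2$ is annihilated by $\Delta-2\coth(2s)\partial_s$. It is bounded and vanishes at $s=0$. Its component $\phi(s)$ along a spherical harmonic with eigenvalue $\nu\geq0$ satisfies
$$\left(\phi'/\sinh2s\right)'=\nu\,\phi/\sinh2s.$$
If $\phi\not\equiv0$ then, up to sign, $\phi$ and $\phi'$ are both positive at some point. Beyond it $\phi'/\sinh2s$ is non-decreasing, which contradicts boundedness. So $\eta_{ss}=0$.

Next we remove the mixed components of $\eta$, using the vector field tangent to $S^3$ obtained by integrating them in $s$. Now $\eta=\eta(s)$ is a family of tensors on $S^3$, of size $O(1+s)$. The equation $\Delta s=0$ and the mixed part of Equation \ref{eq:static} say that $\eta'$ is trace-free and divergence-free (TT). The tangential part says that
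$$\tfrac12\eta''+\coth(2s)\,\eta'=D\Ric_{S^3}(\eta)-2\eta.$$
The operator on the right preserves TT tensors and their orthogonal complement. On TT tensors it equals $\frac12(\nabla^*\nabla+2)$. So each TT mode $\phi(s)$ is regular at $s=0$ and satisfies $(\phi'\sinh2s)'=\nu\,\phi\sinh2s$ with $\nu\geq2$. Such a function is zero or grows exponentially, so it is zero. Thus $\eta$ is independent of $s$ and is an infinitesimal Einstein deformation of the round $S^3$. It is therefore a Lie derivative.

All the vector fields used lift smoothly to $\hat L$, and are $O(r\log r)$ with respect to $\hat g$.
\end{proof}

\begin{prop}\label{prop:inner}
Consider $\Gamma_0$-invariant tensors on $\hat L$.
\begin{enumerate}
\item The solutions of $\hat QY=0$ with $Y=O(r^{1/2})$ are the multiples of one field $Y_1=\partial_{y_4}+O(r^{-3/2})$.
\item The solutions of $\hat Pv=0$ with $v=O(r^{-1/2})$ are the multiples of $\kappa_1:=(\Lie_{Y_1}\hat g,0)$. This element is non-zero and is $O(r^{-5/2})$.
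\end{enumerate}
\end{prop}
\begin{proof}
If $\hat QY=0$ and $Y=O(r^{-3/2})$, integration by parts shows that $Y$ is a Killing field, hence zero. By Remark \ref{rem:asymptotics}, $\hat Q$ is then invertible at this weight. Since $\hat Q\partial_{y_4}=O(r^{-4})$ at infinity, this produces $Y_1$. The same remark then gives (1). The field $Y_1$ is not Killing, so $\kappa_1\neq0$. Clearly $\hat P\kappa_1=0$.

Conversely, let $\hat Pv=0$ with $v=(h,k)=O(r^{-1/2})$. Then $v=O(r^{-2})$. By Lemma \ref{l:gauge}, $\hat QBv=0$, so $Bv=0$. The remaining equations are $D\Ric(h)+\nabla^2k=0$ and $DR(h)+2\Delta k=0$. They imply $\Delta k=0$, so $k=0$.

Lemma \ref{l:rigidity} and averaging give $h=\Lie_Y\hat g$ with $Y=O(r^{3/2})$ invariant. Since $Bv=0$ we have $\hat QY=0$, so $Y$ is asymptotically affine. As $h$ decays, the linear part of $Y$ is a rotation of $\R^4$. It vanishes by invariance, and (1) applies.
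\end{proof}

We fix $\zeta$ to be $\kappa_1$ times a non-negative radial cut-off function with compact support, chosen so that $(\zeta,\kappa_1)>0$.

\part{Connect sums and uniform estimates}

We now join the two building blocks. We first measure how far the result is from being a soliton, then invert the linearized operators uniformly.

\section{The parametric connect sum}

Fix a small $r_1>0$ such that the tube $\{r\leq3r_1\}$ around $O$ lies in $\{|x|<\frac14\}$ and is disjoint from its other images under $\Gamma$. Let $\lambda=(b,a)$ vary in a small disc around the origin.

At points of $O_a$, an invariant metric is block diagonal with respect to $(y_1,y_2)$, $(\tau,y_3)$ and $y_4$. It can thus be made a multiple of $g_\flat$ by an equivariant linear map fixing $\partial_\tau$. Using a cut-off function we obtain diffeomorphisms $\Psi_\lambda$ of $L$, smooth in $\lambda$ and supported in the tubes, with the following properties:
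\begin{enumerate}
\item $\Psi_0=\mathrm{Id}$, $\Psi_{-\lambda}=\iota\Psi_\lambda\iota$ and $\Psi_\lambda(O)=O_a$.
\item The pair $z_\lambda=(g_\lambda,f_\lambda):=\Psi_\lambda^*z_b$ satisfies $g_\lambda=n_\lambda^2g_\flat$ along $O$, for some $n_\lambda>0$.
\end{enumerate}
Let $c_\lambda$ be the value of $f_\lambda$ on $O$. Then $n_\lambda^3e^{-c_\lambda}=m(\lambda)$. We still have $E(z_\lambda)=\mu(b)\nabla\K(z_\lambda)$, and this vanishes in the tubes. Set $X:=\partial_a\Psi_\lambda|_{\lambda=0}$. It equals $\partial_{y_4}$ along $O$.

\begin{definition}\label{def:sum}
Let $p$ be a large integer and $\ep:=1/p$. In $L/\Z_p$ the coordinate $\tau$ has period $2\pi\ep$. Let $\hat g_\ep$ be the metric $\ep^2\hat g$, written in the coordinates $(\ep\tau,\ep y)$. Define $L_p$ by replacing the region $\{r\leq\ep\}$ in each tube of $L/\Z_p$ with the corresponding region of $(\hat L,\hat g_\ep)$. The group $\Gamma$ and the reflection $\iota$ act on $L_p$.

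Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $\bar z_\lambda=(\bar g_\lambda,\bar f_\lambda)$ to be $z_\lambda$ outside the tubes, and inside them
\begin{align*}
\bar g_\lambda&:=n_\lambda^2g_\flat+\chi(r/r_1)\,n_\lambda^2(\hat g_\ep-g_\flat)+(1-\chi(r/\ep))(g_\lambda-n_\lambda^2g_\flat),\\
\bar f_\lambda&:=c_\lambda+(1-\chi(r/\ep))(f_\lambda-c_\lambda).
\end{align*}
We extend $r$ to an invariant function on $L_p$ which is comparable to $1$ outside the tubes. Note that $r\geq\ep/2$ everywhere.
\end{definition}

The reference pair on $L_p$ is $\bar z_0=(\bar g_0,0)$. We multiply all integrals over $L_p$ by $p$, so that away from the tubes they agree with integrals over $L$. The radial volume element in the tubes is then comparable to $r^3dr$. The functional $\K$ makes sense on $L_p$, and $\K(\bar z_\lambda)=b$.

\begin{lemma}\label{l:topology}
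The manifold $L_p$ is simply connected and $H_2(L_p;\Z)=\Z^{j+1}$. It is spin if and only if $p$ is odd.
\end{lemma}
\begin{proof}
The quotient $Z:=L/S^1$ is the non-trivial $S^2$-bundle over $S^2$, because the weight $3$ is odd. Let $e$ be the Euler class of $L\to Z$. It is primitive since $L$ is simply connected. As $L$ is spin and $Z$ is not, the Gysin sequence gives $w_2(Z)=e$ mod $2$.

The circle bundle $L/\Z_p\to Z$ has Euler class $pe$. So its total space has $H_2=\Z$, and $\pi_1=\Z_p$ is generated by a fibre. Removing $j$ fibres changes neither group. Gluing in the copies of $D^2\times S^3$ kills $\pi_1$ and gives an exact sequence
$$0\to\Z\to H_2(L_p)\to\Z^j\to\Z_p\to0.$$
Hence $H_2(L_p)=\Z^{j+1}$.

Let $Z'$ be $Z$ minus $j$ balls. Then $L_p$ bounds the disc bundle over $Z'$ with Euler class $pe$. So $w_2(L_p)$ is the pull-back of $(p+1)e$. This pull-back is injective on $H^2(Z';\Z_2)$, by duality and because $H^4(Z';\Z_2)=0$.
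\end{proof}

From here on, all constants are independent of $p$, and all estimates also hold for derivatives with respect to $\lambda$. This is possible because the position of the local model is fixed: $\lambda$ enters there only through the constants $n_\lambda$, $c_\lambda$.

\begin{prop}\label{prop:error}
The tensor $E(\bar z_\lambda)-\mu(b)\nabla\K(\bar z_\lambda)$ is $O(\ep^2r^{-3})$. Furthermore
$$\W(\bar z_\lambda)=w(b)-4\pi^3j\,\ep^2m(\lambda)+O(\ep^{8/3}).$$
\end{prop}
\begin{proof}
The tensor vanishes outside the tubes. For $r\leq2\ep$, the pair $\bar z_\lambda$ differs from the steady solution $(n_\lambda^2\hat g_\ep,c_\lambda)$ by $O(\ep)$ in the rescaled $C^k$ norms. So there $E=O(\ep^{-1})$, as required.

For $r\geq2\ep$ we have $\bar z_\lambda=z_\lambda+(H,0)$ with $H=O(\ep^2r^{-2})$. The pair $z_\lambda$ solves the equation in the tubes. It differs from $(n_\lambda^2g_\flat,c_\lambda)$ by $O(r)$, and its derivatives are bounded. For $r\leq r_1$ the metric $n_\lambda^2g_\flat+H$ is Ricci-flat. The error is thus bounded by $r|\nabla^2H|+|\nabla H|+|H|$, which is $O(\ep^2r^{-3})$. For $r\geq r_1$ it is simply $O(\ep^2)$.

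To expand $\W$ we cut at $r=\rho:=\ep^{2/3}$. On $\{r\leq\rho\}$ the integrand of $\W$ is $O(1)$ for $z_\lambda$ and $O(1+\ep^2r^{-3})$ for $\bar z_\lambda$. Both integrals are $O(\rho^4+\ep^2\rho)=O(\ep^{8/3})$.

On $\{r\geq\rho\}$ we expand to first order in $H$. The quadratic remainder is $O(\ep^4r^{-6})$ and integrates to $O(\ep^4\rho^{-2})=O(\ep^{8/3})$. Since $E(z_\lambda)=0$ on the support of $H$, the linear term is the divergence of
$$e^{-f_\lambda}\big(\dv H-\nabla\tr H+O(|H|)\big).$$
By Equation \ref{eq:tail}, at $r=\rho$ we have $\dv H-d\tr H=\ep^2r^{-3}dr$, up to a relative error $O(\rho+\ep^2\rho^{-2})=O(\ep^{2/3})$. To the same accuracy, the outward unit normal of $\{r\geq\rho\}$ is $-n_\lambda^{-1}\partial_r$, and each boundary component has normalized area $2\pi\cdot2\pi^2\rho^3n_\lambda^4$. Each tube therefore contributes $-4\pi^3\ep^2n_\lambda^3e^{-c_\lambda}+O(\ep^{8/3})$.
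\end{proof}

\section{The linearized operators on connect sums}

Fix a H\"older exponent $\theta\in(0,1)$. For an invariant tensor $u$ on $L_p$ set
$$\|u\|_{k,\beta}:=\sup r^{-\beta}\Big(\sum_{i\leq k}r^i|\nabla^iu|+r^{k+\theta}[\nabla^ku]_\theta\Big),$$
and let $C^k_\beta$ be the corresponding Banach space. The seminorm is taken over balls of radius a small fixed multiple of $r$. Away from the core of the local models we compute it after unwrapping the short circle. After rescaling by $r^{-1}$ these balls have uniformly bounded geometry, so the local Schauder estimates are uniform.

Transplant $\zeta$ to each local model in $L_p$, keeping its pointwise norm, and multiply it by $\ep^{-5/2}$. Call the result $\zeta_\ep$. It is bounded in $C^0_{-5/2}$. The functional $\ell(v):=\ep^{-1}(\zeta_\ep,v)$ is uniformly bounded on $C^0_{-1/2}$. Set $T:=\partial_a\bar z_\lambda|_{\lambda=0}$. It is bounded in each $C^k_0$, and away from the local models it converges to $\Lie_Xz_0$.

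\begin{theorem}\label{thm:uniform}
For large $p$ the following maps are isomorphisms, and their inverses are bounded independently of $p$.
\begin{enumerate}
\item The map $C^2_{-1/2}\oplus\R^2\to C^0_{-5/2}\oplus\R^2$ defined by
$$(v,c_1,c_2)\mapsto\big(Pv-c_1\nabla\K-c_2\zeta_\ep,\ D\K(v),\ \ell(v)\big).$$
\item The map $C^2_{1/2}\oplus\R\to C^0_{-3/2}\oplus\R$ defined by
$$(Y,c)\mapsto(Bv,\ell(v)),\qquad v:=\Lie_Y\bar z_0+cT.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Both maps have index zero, by Lemma \ref{l:gauge}. So it suffices to prove a uniform lower bound. Let $u$ denote $v$ in case (1) and $Y$ in case (2), and let $\beta$ be $-\frac12$, respectively $\frac12$.

If there is no such bound, we find $p\to\infty$ and elements of norm one whose images tend to zero. After passing to a subsequence, the real parameters converge. By the Schauder estimates, either their limit is non-zero or $\sup r^{-\beta}|u|$ stays bounded below. We examine three regions.

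\textit{The outer region.} Lift to $L$. A subsequence converges in $C^2_{loc}$, away from the circles $\Gamma\cdot O$, to a solution which is $O(r^\beta)$. The circles have codimension four, so the equation holds across them in the sense of distributions, and the limit is smooth.

In case (1) we get $Pv=c_1\nabla\K$ and $D\K(v)=0$. Pairing with $\kappa_0$ gives $c_1=0$, and then $v=0$ by Lemma \ref{l:outerkernel}. In case (2) we get $Q(Y+cX)=0$, so $Y=-cX$. But $Y$ vanishes on $O$, since it is $O(r^{1/2})$, while $X$ does not. Hence $c=0$ and $Y=0$.

\textit{The local model.} Rescale lengths by $(\sqrt{11}\,\ep)^{-1}$, and multiply $u$ by the power of $\ep$ which preserves its weighted norm. We obtain a limit on $(\hat L,\hat g)$ which is $O(r^\beta)$.

In case (1), $\hat Pv$ is a fixed non-zero multiple of $c_2\zeta$, and $(\zeta,v)=0$. Pair with $\kappa_1$. There is no boundary term since $\kappa_1=O(r^{-5/2})$, so $c_2=0$. Proposition \ref{prop:inner} then gives $v=0$. In case (2) the term $cT$ disappears in the limit, because it is bounded while $\Lie_Y\bar z_0$ is measured in units of $\ep^{-1/2}$. We get $\hat QY=0$ and $(\zeta,\Lie_Y(\hat g,0))=0$. Proposition \ref{prop:inner} gives $Y=0$.

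\textit{The neck.} We now know that the real parameters tend to zero. So $r^{-\beta}|u|$ is bounded below at a sequence of points, and by the above these satisfy $r\to0$ and $r/\ep\to\infty$. Rescale at these points and unwrap the circle. We obtain a non-zero solution of the flat system on $\R^4\setminus\{0\}$, bounded by $Cr^\beta$. This contradicts Remark \ref{rem:asymptotics}.
\end{proof}

\part{Ricci solitons}

The uniform estimates reduce Equation \ref{eq:soliton} to the search for a critical point of a function of $\lambda$. We use the standard variational form of the Lyapunov-Schmidt method, taking care of the diffeomorphism group.

\section{Reduction to two variables}

\begin{prop}\label{prop:solve}
For $\lambda$ in a fixed small disc and $p$ large, there are $v$, $\mu$, $\nu$, depending smoothly on $\lambda$, such that the pair $z:=\bar z_\lambda+v$ is smooth and satisfies
\begin{equation}\label{eq:reduced}
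E(z)-\mu\nabla\K(z)+B^*Bv=\nu\zeta_\ep,\qquad\K(z)=b,\qquad\ell(v)=0.
\end{equation}
Furthermore $\|v\|_{2,-1/2}=O(\ep^{3/2})$. Replacing $\lambda$ with $-\lambda$ replaces $z$ with $\iota^*z$.
\end{prop}
\begin{proof}
Write $(v,\mu-\mu(b),\nu)=\ep^{1/2}U$ and divide the system by $\ep^{1/2}$. This gives an equation $\mathcal F(\lambda,U)=0$ between the spaces of Theorem \ref{thm:uniform}(1).

Since $r\geq\ep/2$, we have $\|v\|_{2,0}\leq C\|U\|$. The operator $E$ is quasilinear of order two, with coefficients smooth in $z$. Hence on a fixed small ball $D_U\mathcal F$ is bounded uniformly in $p$, together with its derivatives in $(\lambda,U)$. At $(0,0)$ it is the map of Theorem \ref{thm:uniform}(1). By Proposition \ref{prop:error},
$$\|\mathcal F(\lambda,0)\|\leq C\ep^{-1/2}\sup r^{5/2}\ep^2r^{-3}\leq C\ep,$$
and likewise for its derivatives in $\lambda$.

The Contraction Mapping Theorem gives a unique small solution $U$, and $U=O(\ep)$. Differentiating the equation gives the same bound for the derivatives of $U$ in $\lambda$. Smoothness follows from ellipticity, and the symmetry from uniqueness.
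\end{proof}

Define the even function
$$G(\lambda):=\W(z)+\tfrac12(Bv,Bv).$$

\begin{prop}\label{prop:critical}
After shrinking the disc independently of $p$, every critical point of $G$ satisfies $E(z)=0$.
\end{prop}
\begin{proof}
Set $E':=E(z)-\mu\nabla\K(z)$. Differentiating $G$ and using the three equations in (\ref{eq:reduced}) gives
$$\partial_aG=(E',\partial_a\bar z_\lambda),\qquad\partial_bG=(E',\partial_b\bar z_\lambda)+\mu.$$
Both $\W$ and $\K$ are invariant under diffeomorphisms, so $(E',\Lie_Yz)=0$ for all invariant $Y$. Also $E'=-B^*Bv+\nu\zeta_\ep$. At a critical point it follows that
\begin{equation}\label{eq:orthogonal}
-(Bv,Bv')+\ep\nu\,\ell(v')=0\qquad\text{for all }v'=\Lie_Yz+c\,\partial_a\bar z_\lambda.
\end{equation}
We have $\|z-\bar z_0\|_{2,0}+\|\partial_a\bar z_\lambda-T\|_{1,0}\leq C(|\lambda|+\ep)$. So the map $(Y,c)\mapsto(Bv',\ell(v'))$ is a small perturbation of the map in Theorem \ref{thm:uniform}(2), and is surjective. Equation \ref{eq:orthogonal} then forces $Bv=0$ and $\nu=0$. Thus $E'=0$, and $\partial_bG=0$ gives $\mu=0$.
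\end{proof}

\begin{prop}\label{prop:expansion}
In the $C^2$ norm on the disc,
$$G(b,a)=w(b)-4\pi^3j\,\ep^2m(b,a)+O(\ep^{8/3}).$$
\end{prop}
\begin{proof}
Since $\K(z)=\K(\bar z_\lambda)$, we may replace $\W$ with $\W-\mu(b)\K$ when computing $\W(z)-\W(\bar z_\lambda)$. Expand to first order in $v$, using $v=O(\ep^{3/2}r^{-1/2})$. By Proposition \ref{prop:error} the linear term is bounded by
$$C\int_0^1\ep^2r^{-3}\cdot\ep^{3/2}r^{-1/2}\cdot r^3dr\leq C\ep^{7/2}.$$
The quadratic remainder and $(Bv,Bv)$ are bounded by
$$C\int_0^1\ep^3r^{-3}\cdot r^3dr\leq C\ep^3.$$
The same bounds hold for the derivatives in $\lambda$. Now apply the expansion of $\W(\bar z_\lambda)$ in Proposition \ref{prop:error}.
\end{proof}

\section{Application: solitons which are neither Einstein nor K\"ahler}

\begin{theorem}\label{thm:main}
For each $j\geq1$ there is $C>0$ such that, for all sufficiently large $p$, the manifold $L_p$ carries a smooth solution $(g,f)$ of $\Ric(g)+\nabla^2f=g$ with
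$$\frac1{Cp}\leq\max f-\min f\leq\frac Cp,\qquad\vol(L_p,g)\leq\frac Cp.$$
In particular $g$ is not Einstein.
\end{theorem}
\begin{proof}
Write $G=w(b)-\ep^2M_p(b,a)$. By Proposition \ref{prop:expansion}, the even functions $M_p$ converge in $C^2$ to $4\pi^3j\,m$. By Proposition \ref{prop:outer}(3), on a fixed neighbourhood of the origin their Hessians are bounded and uniformly negative definite.

For $b$ in a fixed small interval, the function $a\mapsto M_p(b,a)$ thus has a unique maximum point $a(b)$ near $0$, which depends smoothly on $b$. The function $M(b):=M_p(b,a(b))$ is even, and $M''$ lies between two negative constants independent of $p$. So $-M'(b)$ is comparable to $b$ for $b>0$. By Proposition \ref{prop:outer}(2),
$$\frac{d}{db}G(b,a(b))=-\tfrac{24}5Vb^3\left(1+O(b^2)\right)-\ep^2M'(b).$$
There are therefore constants $0<C_1<C_2$, independent of $p$, such that this is positive at $b=C_1\ep$ and negative at $b=C_2\ep$. It vanishes at some $b$ in between. Then $(b,a(b))$ is a critical point of $G$. By Proposition \ref{prop:critical}, the corresponding pair $z=(g,f)$ solves Equation \ref{eq:soliton}.

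Outside the tubes, Propositions \ref{prop:outer}(1) and \ref{prop:solve} give $f=3bx+O(\ep^{3/2})$. Since $b\geq C_1\ep$, this is the lower bound on the oscillation of $f$. Everywhere on $L_p$ we have $\bar f_\lambda=O(b)$ and $v=O(\ep)$, which gives the upper bound. The metric $g$ is uniformly equivalent to $\bar g_0$, whose volume without the factor $p$ is $O(1/p)$.

If $g$ were Einstein, $\nabla^2f$ would be a constant multiple of $g$. On a closed manifold this makes $f$ constant.
\end{proof}

\begin{corollary}\label{cor:main}
Let $M$ be a closed simply connected $5$-manifold such that $H_2(M;\Z)$ is torsion-free of rank at least two. Then $M$ carries infinitely many pairwise non-homothetic shrinking Ricci solitons, each of which is irreducible, non-Einstein and non-K\"ahler.
\end{corollary}
\begin{proof}
By Barden's theorem \cite{barden}, a closed simply connected $5$-manifold with torsion-free $H_2$ is determined up to diffeomorphism by the rank of $H_2$ and by whether it is spin. Take $j=b_2(M)-1$. By Lemma \ref{l:topology}, $M$ is diffeomorphic to $L_p$ for all large $p$ of one parity.

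Equation \ref{eq:soliton} fixes the scale of $g$, since the average scalar curvature must be $5$. The volumes in Theorem \ref{thm:main} tend to zero, so we obtain infinitely many homothety classes.

None of the metrics is K\"ahler, since the dimension is odd. If one were reducible it would be, by de Rham's theorem, a product of closed manifolds of dimensions two and three. Equation \ref{eq:soliton} restricts to each factor. Both factors would then satisfy $\Ric=g$, by \cite{hamilton} and \cite{ivey}, so the product would be Einstein. This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} also rules out a gap theorem in terms of the potential alone. On a fixed closed $5$-manifold, non-Einstein solutions of Equation \ref{eq:soliton} can have arbitrarily small $\max f-\min f$.
\end{remark}

\end{document}
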